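\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Rh}{\widehat{R}}
\newcommand{\Gt}{\widetilde{G}}

\begin{document}

\title[Commutator width of arithmetic groups]{Commutator width of arithmetic groups\\in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{commutator width, unipotent factorization, global function field}
\subjclass[2020]{Primary 20G30; Secondary 20F12, 19C20}
\begin{abstract}
Every isotropic $S$-arithmetic group of $S$-rank at least $2$ over a global function field of characteristic $p>3$ is shown to have, up to finite index, a unipotent factorization of bounded length. Consequently commutators, values of any word and conjugacy classes all have finite width in it.
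\end{abstract}
\maketitle

\section{Introduction}
Bounds on the commutator width of a linear group over a ring usually come from a factorization into boundedly many unipotent triangular subgroups. This is the route taken for rings of stable rank $1$ in \cite{VW} and, for all Chevalley groups, in \cite{Smo}. In dimension one the existence of such a factorization becomes a question of arithmetic. There is none for $SL_3(\mathbb{C}[x])$ \cite{vdK}, whose commutator width is infinite \cite{DV}. There is one for Chevalley groups of rank at least $2$ over rings of integers of number fields \cite{CK,Tav} and of function fields \cite{Nica,Trost,KPV}.

Burger and Monod \cite{BM} asked whether all higher rank arithmetic groups have finite commutator width. Avni and Meiri \cite{AM} conjectured that, over any global field, even their conjugacy classes have finite width. For non-split groups the results of \cite{ER,AM,AM2} concern particular families over number fields.

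This paper treats all isotropic groups over function fields of characteristic $p>3$. We prove that in $S$-rank at least $2$ a subgroup of finite index is a product of boundedly many integral unipotent radicals (Theorem~\ref{thm:fact}). It follows that commutators, words and conjugacy classes have finite width (Theorem~\ref{thm:width}). Anisotropic groups over a function field are of type $\mathsf{A}$ \cite{Har}, so for the other types no isotropy assumption is needed.

The passage to an ultrapower is due to Carter, Keller and Paige \cite{Mor}, and the idea of computing a congruence kernel there is due to Avni and Meiri \cite{AM}. The outline is that of the solution of the congruence subgroup problem \cite{Rag,PRap,PRap2}. The main new steps are the relations of Lemma~\ref{lem:rank-one}, which extend an argument of Vaserstein for $SL_2$ \cite{Vas} to all groups of relative rank one, and the finiteness statements of Section~\ref{sec:symbols}.

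Let $K$ be a global function field of characteristic $p>3$ with constant field $\mathbb{F}_\kappa$. Let $S$ be a nonempty finite set of places and $O$ the ring of $S$-integers. Let $G\leqslant GL_n$ be a simply connected, absolutely almost simple, isotropic $K$-group with $\sum_{v\in S}\rk_{K_v}G\geqslant2$. By $U^\pm$ we denote the unipotent radicals of two opposite minimal parabolic $K$-subgroups. We write $[g,h]=ghg^{-1}h^{-1}$, and $H(q)$ stands for the principal congruence subgroup of level $q$ in a subgroup $H$.

The coroot $\lambda$ of the highest relative root defines a grading $\g=\g_{-2}\oplus\dots\oplus\g_2$ of $\Lie G$ and opposite parabolic subgroups $MV^\pm$. Let $Z^\pm\leqslant V^\pm$ be the root subgroups with Lie algebras $\g_{\pm2}$. The superscript $+$ is often omitted. We identify $V^\pm$ with its Lie algebra by the $M$-equivariant map $\exp$, for which $\exp X\exp Y=\exp(X+Y+\frac12[X,Y])$. There is a homomorphism $SL_2\to G$ with torus $\lambda$ and root elements $x_\pm(s)\in Z^\pm$, and
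\begin{equation}\label{eq:sl2}
x_+(s)x_-(t)=x_-(t/a)\,\lambda(a)\,x_+(s/a),\qquad a=1+st.
\end{equation}

Fix a nonprincipal ultrafilter on $\mathbb{N}$. Let $F$, $R$, $\Rh$, $\A$ be the ultrapowers of $K$, of $O$, of the profinite completion of $O$ and of the ring of adeles away from $S$. Places, ideals and exponents are allowed to be internal, and objects that come from $K$ are called standard. Generation of groups, and the word ``finite'' as opposed to ``hyperfinite'', keep their ordinary meaning. We use \emph{saturation}: an internal set covered by countably many internal sets is covered by finitely many of them.

The subgroups $q\Rh$, $0\neq q\in R$, define the topology of $\A$. For an internal set $\Sigma$ of places outside $S$ we write $\A_\Sigma$ for the corresponding factor of $\A$ and $g_\Sigma$ for the component of $g$. Dirichlet's theorem on primes and the strong approximation theorem \cite{Pra} transfer to $F$. Looking at the big cell, one sees that $M(F)$ is dense in $M(\A_\Sigma)$ for hyperfinite $\Sigma$.

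\section{Unipotent elements over the ultrapower}
\begin{lemma}\label{lem:norms}
Let $f\colon C\to Q$ be an epimorphism of $K$-tori whose kernel is a torus. Suppose that for each finite set $\Sigma$ of places avoiding a fixed finite set $\Sigma_0$ there is a homomorphism of tori $C_\Sigma\to Q$ which is onto on $K_v$-points for $v\in\Sigma$, with $\dim C_\Sigma$ bounded. Then the images of $C(F)$ and of all $C_\Sigma(F)$, $\Sigma$ hyperfinite, generate a subgroup of finite index in $Q(F)$.
\end{lemma}
\begin{proof}
Enlarge $\Sigma_0$ so that $f(C(K_v))$ contains the maximal compact subgroup of $Q(K_v)$ for $v\notin\Sigma_0$. The elements lying in $f(C(K_v))$ for all $v\in\Sigma_0$ form a subgroup $Q_0$ of finite index in $Q(K)$. Finitely many elements of $Q_0$ lie, for a suitable $\Sigma$, everywhere locally in the image of $C\times C_\Sigma\to Q$. The kernel $T$ of this map is a torus of bounded dimension. By Tate--Nakayama duality the number of locally trivial classes in $H^1(K,T)$ is bounded by a constant $b$. So among any $b+1$ elements of $Q_0$ two are congruent modulo the image of some $C(K)\times C_\Sigma(K)$. This statement transfers to $F$.
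\end{proof}

\begin{lemma}\label{lem:KT}
The group $G(F)$ is generated by $U^+(F)$ and $U^-(F)$.
\end{lemma}
\begin{proof}
Let $G(F)^+$ be the subgroup they generate. It is enough to show that its index is finite. Indeed, saturation and transfer then cover $G(K)$ by finitely many translates of a bounded product of the groups $U^\pm(K)$. Since $G(K)=G(K)^+$ \cite[Th\'eor\`eme 8.1]{Gil}, the group $G(K)$ is itself such a product, and this transfers back.

By \cite[Th\'eor\`eme 7.2]{Gil}, $G(F)^+$ is the R-equivalence class of $1$. Let $M_0$ be a minimal Levi subgroup, $M_0'$ its derived group and $Q=M_0/M_0'$. As $G(F)=G(F)^+M_0(F)$, two statements remain to be checked.

\emph{The R-trivial elements of $M_0(F)$ map onto a subgroup of finite index in $Q(F)$.} Let $L$ split a maximal torus of $M_0$. The norm $C=R_{L/K}Q_L\to Q$ factors through this torus. If $G$ is quasi-split at all $v\in\Sigma$, weak approximation gives a maximal torus $T\leqslant M_0$ lying in a Borel subgroup over each of these $K_v$. Then $T$ and $T\cap M_0'$ are quasi-trivial over $K_v$, so $T(K_v)\to Q(K_v)$ is onto. Let $C_\Sigma$ be the product, over the subextensions $L'$ of the splitting field of $T$, of the restrictions of scalars of the maximal $L'$-split subtori of $T$. The norm map $C_\Sigma\to T$ is onto on $K_v$-points for $v\in\Sigma$. These maps come from a finite list of maps of Galois lattices, so their ultraproducts are morphisms of $F$-tori. The tori $C$ and $C_\Sigma$ are quasi-trivial, hence R-trivial, and Lemma~\ref{lem:norms} applies.

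\emph{The group $M_0'(F)$ has finitely many R-equivalence classes.} By \cite{Har}, after a change of the ground field, we deal with groups $SL_1(D)$ and with special unitary groups over a division algebra $D$.

Reduced norms are surjective over all finite separable extensions of $F$, so the argument of Wang \cite{Wang} gives $SL_1(D_F)=[D_F^*,D_F^*]$. Namely, one may assume that the index is a power of a prime $\ell$ and that a given $x$ of norm $1$ generates a separable maximal subfield $L$. After an extension of degree prime to $\ell$, the field $L$ contains a cyclic extension $L_0$ of degree $\ell$. Then $N_{L/L_0}(x)=\sigma(y)/y$, where $y$ is a reduced norm from the centralizer of $L_0$. So $x$ is a commutator times an element of norm $1$ in that centralizer, and induction applies.

In the unitary case the group of classes is $\{x\in D_F^*\mid\Nrd x\in F\}/B$, where $B$ is generated by the symmetric elements \cite{CM}. The group $B$ contains $[D_F^*,D_F^*]$ \cite[\S17]{KMRT}, so the group of classes embeds in $F^*/\Nrd B$. Now $\Nrd B$ contains the norms from $F[s]$ for each symmetric $s$ with separable reduced characteristic polynomial. By weak approximation this polynomial can be made split at any given set of places avoiding a fixed finite set. Apply Lemma~\ref{lem:norms} with $Q=\mathbb{G}_m$.
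\end{proof}

\section{Open subgroups}
\begin{definition}
A subgroup of $G(F)$ is \emph{open on} a unipotent $F$-subgroup $N$ if it contains $N(q)$ for some nonzero $q\in R$.
\end{definition}

\begin{remark}\label{rmk:sqfree}
For $0\neq\delta\in R$ the differences of squarefree elements congruent to $1$ modulo $\delta$ include a nonzero ideal.
\end{remark}
\begin{proof}
By transfer it is enough to prove this in $O$. Multiply $\delta$ by enough small primes to make $\sum_{\p\nmid\delta}|O/\p|^{-2}$ small. Counting in large Riemann--Roch spaces shows that more than half of the elements $z\in1+\delta O$ are squarefree. So for each $k\in\delta O$ there is $z$ with both $z$ and $z+k$ squarefree.
\end{proof}

Suppose for the moment that $\rk_KG=1$, so that $V^\pm=U^\pm$. The nonzero $M$-modules $\g_i$, $i\neq0$, are irreducible over $K$ and over $F$, and $[\g_1,\g_1]=\g_2$ if $\g_1\neq0$ \cite{ABS}. Let $N^\pm$ be either $Z^\pm$ or $V^\pm$. Call an element of $N^\pm(F)$ \emph{generic} if it is nontrivial and, when $N\neq Z$, lies outside $Z^\pm$.

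\begin{remark}\label{rmk:span}
For any subgroup, the $X\in\Lie N(F)$ such that it is open on $\exp(FX)$ form a Lie subalgebra. If $x\in N(F)$ is generic and $\Sigma$ is hyperfinite, the $M(\A_\Sigma)$-conjugates of $x_\Sigma$ generate $N(\A_\Sigma)$.
\end{remark}
\begin{proof}
The first claim follows from the formula for $\exp X\exp Y$. For the second, the image of the generated group in the lowest graded piece is stable under $\lambda(\A_\Sigma^*)$, so it is an $\A_\Sigma$-module. It is the whole piece by irreducibility. If this piece is $\g_1$, commutators give $Z(\A_\Sigma)$.
\end{proof}

Put $E_q=\langle N(q),N^-(q)\rangle$. This group is normalized by $M(R)$. For $y\in N^-(\A)$ we write $yE_q$ for the coset $y'E_q$, where $y'$ is any element of $N^-(F)\cap yN^-(q\Rh)$.

\begin{lemma}\label{lem:rank-one}
Let $\rk_KG=1$. For one of the two choices of $N$ the following holds.
\begin{itemize}
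\item[(a)] There is a homogeneous $X\in\Lie N(K)$ with $\exp X$ generic, such that for each hyperfinite $\Sigma$ there is a generic $y\in N^-(F)$ for which the stabilizers of all cosets $y_\Sigma E_q$ are open on $\exp(FX)$.
\item[(b)] For disjoint hyperfinite $\Sigma_1,\Sigma_2$ there are nontrivial $x\in N(F)$ and $y\in N^-(F)$ such that for each $q$ there is a relation $x'y'=y''ex''$ in $G(F)$ with $e\in E_q$,
\[ x',x''\in x_{\Sigma_1}N(q\Rh),\qquad y',y''\in y_{\Sigma_2}N^-(q\Rh). \]
\end{itemize}
\end{lemma}
\begin{proof}
We distinguish three cases:
\begin{enumerate}
\item $|S|\geqslant2$;
\item $S=\{v\}$, the derived group of $M$ has a $K$-simple factor $M_1$ with $M_1(K_v)$ noncompact, and either $M_1$ acts nontrivially on $\g_2$ or $\dim\g_2=1$;
\item $S=\{v\}$, $\g_1\neq0$, and $G=SU(D,h)$ for an involution of the second kind, where $v$ splits in the centre $K'$ of $D$.
\end{enumerate}
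To see that these are exhaustive, let $S=\{v\}$ and consult the tables of \cite{Tits}, remembering that the anisotropic kernel is of type $\mathsf{A}$. The centre of $M$ has dimension greater than $1$ only for unitary groups with $\g_1\neq0$, and then it is isogenous to $R_{K'/K}\mathbb{G}_m$. So outside case (3) the derived group of $M$ is noncompact at $v$.

If $\g_1=0$, all its factors act nontrivially on $\g_2$. If $\g_1\neq0$ and $\dim\g_2>1$, there are two possibilities. Either $G=SU(D,h)$ with $D$ noncommutative; as $v$ does not split, $D$ splits at $v$, and we take $M_1=R_{K'/K}SL_1(D)$. Or $G$ has type $\mathsf{C}_3$, and the two factors are isomorphic, so both are noncompact.

Below $q$ may be replaced by any multiple. We assume it to be divisible by the places in $\Sigma$, $\Sigma_1$, $\Sigma_2$ and by the denominators of all standard data.

\emph{Case} (1). Take $N=Z$ and $\exp(sX)=x_+(s)$. By \eqref{eq:sl2}, $\lambda(a)\in E_q$ for all units $a$ of $R$ close enough to $1$. Fix $\varepsilon\in O^*$ of infinite order and put $\delta=\varepsilon^n-1$. A suitable $n$ makes $\delta$ divisible by any given element.

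Suppose that $s\in R$ has valuation at most that of $\delta$ at the primes of $\delta$ and is squarefree elsewhere. The order of $\varepsilon$ modulo a prime is coprime to $p$. So for some $m\equiv1\pmod p$ one has $t=(\varepsilon^{nm}-1)/s\in R$. Then $a=1+st$ is a unit and $st\equiv\delta\pmod{\delta^2}$. We apply \eqref{eq:sl2} to such pairs $s,t$.

For (a) let $y=x_-(1)$, and choose $0\neq c\in R$ with $x_-(c)\in y_\Sigma N^-(q\Rh)$. Let $\delta$ be highly divisible by $cq$, and let $s=z\delta/c$ with $z\equiv1\pmod\delta$ squarefree. Then $t\equiv t/a\equiv c\pmod\delta$, so $x_+(s)$ fixes $x_-(c)E_q$. Now use Remark~\ref{rmk:sqfree}.

For (b) let $x=x_+(1)$ and $y=x_-(1)$, and let $\delta$ be highly divisible by $q$. Choose $s$ close to $1$ at $\Sigma_1$, with $s/\delta$ close to $1$ at $\Sigma_2$, and with about half the valuation of $\delta$ at the other primes of $q$. By Dirichlet's theorem it can be taken squarefree elsewhere. Then $t$ is close to $1$ at $\Sigma_2$ and to $0$ at the other primes of $q$, and \eqref{eq:sl2} is the required relation.

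\emph{Case} (2). If $M_1$ acts nontrivially on $\g_2$, put $N=Z$ and $d=2$. Otherwise put $N=V$ and $d=1$. There are $Y\in\g_{-d}(K)$ and $\xi\in\Lie M_1(K)$ with
\[ \xi Y\neq0,\qquad [Y,\xi Y]=0. \]
For $d=2$ the second condition is vacuous. For $d=1$ it is one linear condition on $\xi$, while $(\Lie M_1)Y$ has dimension at least $2$ for general $Y$.

Put $u=\exp Y$. The Bruhat decomposition gives $x\in N(K)$, $u_1\in N^-(K)$ and $w\in G(K)$ inverting $\lambda$, with $x=u_1wu$. The element $x$ is generic, since $x\in Z$ if and only if $u\in Z^-$. Let a subscript $s$ denote conjugation by $\lambda(s)$, and put $\theta'=w\theta w^{-1}$ for $\theta\in M_1(F)$. Then
\begin{equation}\label{eq:theta}
x_s\cdot[u_s^{-1},\theta]=[u_{1,s},\theta']\cdot\theta'\theta^{-1}\cdot\theta x_s\theta^{-1}.
\end{equation}
Applying this with one fixed $s$ such that $x_s\in N(q)$, we find a multiple $q'$ of $q$ such that $\theta'\theta^{-1}\in E_q$ for all $\theta\in M_1(q')$.

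Let $\theta(\tau)$ be a germ of a $K$-curve in $M_1$ with $\theta(0)=1$ and derivative $\xi$. As $s\to0$ in any completion,
\[ [u_s^{-1},\theta(s^d)]=\exp(-s^{-d}Y)\exp\bigl(s^{-d}\theta(s^d)Y\bigr) \]
tends to a generic element $y\in N^-(K)$, because $[Y,\theta(\tau)Y]=O(\tau^2)$. By \eqref{eq:theta} the other commutator has the same limit.

For (a) let $s\neq0$ lie in a sufficiently small ideal of $R$. By strong approximation choose $\theta\in M_1(R)$ very close to $\theta(s^d)$ at $\Sigma$ and to $1$ at the other primes of $sq'$. Then $\theta\in M_1(q')$, and both commutators in \eqref{eq:theta} lie in $y_\Sigma N^-(q\Rh)$. So $x_s$ fixes $y_\Sigma E_q$. If $X$ is the lowest component of $\log x$, then
\[ x_sx_{-s}^{-1}=\exp(2sX)\ \text{ for }d=1,\qquad x_{s+s_0}x_{s-s_0}^{-1}=\exp(4ss_0X)\ \text{ for }d=2. \]

For (b) take $s\in R$ close to $1$ at $\Sigma_1$ and to $0$ at the other primes of $q'$. Take $\theta\in M_1(R)$ very close to $\theta(s^d)$ at $\Sigma_2$ and to $1$ at the other primes of $sq'$. Then \eqref{eq:theta} is the required relation.

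\emph{Case} (3). Take $N=V$. After rescaling $h$ and the involution, there are a hyperbolic pair $e_1,e_3$ and a vector $e_2$ orthogonal to it with $h(e_2,e_2)=1$. This gives a subgroup $H=SU_3(K'/K)$ of $G$. Let $X\in\g_1$ and $Y\in\g_{-1}$ be the elements of $\Lie H$ with $Xe_2=e_1$ and $Ye_2=e_3$.

Since $v$ splits, $K'$ has an $S$-unit $\eta$ of norm $1$ and infinite order. Put $\theta=\operatorname{diag}(\eta^{-1},\eta^2,\eta^{-1})\in H$ and $\vartheta=\eta^3$. The element $\theta$ centralizes $H\cap Z^\pm$ and acts on $\g_{\pm1}\cap\Lie H\cong K'$ by $\vartheta^{\mp1}$. Fix a large standard $k$. After passing to a power of $\eta$, we have $\theta\in G(O)$, and its order modulo $z^k$ is coprime to $p$ for all squarefree $z$.

Put $X_m=[\exp(aX),\theta^m]$ and $Y_n=[\exp(bY),\theta^n]$ for $a,b\in F$. Up to scalars, $X_m\theta^m$ and $Y_n\theta^n$ are unitary reflections along $e_2+ae_1$ and $e_2+be_3$. If $ab=-1$, these vectors are orthogonal and the reflections commute. That is,
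\begin{equation}\label{eq:refl}
X_m\cdot\theta^mY_n\theta^{-m}=Y_n\cdot\theta^nX_m\theta^{-n}.
\end{equation}

For (a) choose $n_1$ with $\theta^{n_1}\equiv1$ modulo each prime of $\Sigma$, and put $y=[\exp Y,\theta^{n_1}]$. Let $0\neq b_0\in R$ be close to $1$ at $\Sigma$ and to $0$ at the other primes of $q$. Fix $m>0$ such that $\psi=\theta^m$ is $1$ modulo a high power of $qb_0$. Let $z$ be squarefree and congruent to $1$ modulo a high power of $qb_0$, and put $b=b_0/z$ and $a=-z/b_0$. Take $n=n_1m'$, where $m'\equiv1$ modulo a high power of $p$ and $\theta^n\equiv1\pmod{z^k}$.

Then $\theta^n$ is close to $\theta^{n_1}$ at $\Sigma$. Hence $Y_n$ and $\psi Y_n\psi^{-1}$ lie in $y_\Sigma N^-(q\Rh)$, while $X_m\in N(q)$. By \eqref{eq:refl}, $X_m$ lies in the stabilizer $B$ of $y_\Sigma E_q$. Modulo $Z$ it equals $\exp(zX')$, where $X'=(\psi X-X)/b_0$.

By Remark~\ref{rmk:sqfree}, for all $t$ in a nonzero ideal $B$ contains an element $g_t\in\exp(tX')(H\cap Z)(F)$. Also $\psi$ normalizes $B$. Now
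\begin{align*}
\psi g_t\psi^{-1}g_t^{-1}&=\exp\bigl(t(\psi X'-X')-\tfrac12t^2[\psi X',X']\bigr),\\
[\psi g_t\psi^{-1},g_{t/2}]&=\exp\bigl(\tfrac12t^2[\psi X',X']\bigr).
\end{align*}
So $B$ is open on the line of $X''=\psi X'-X'$, and on that of $\psi X''$. These two vectors span $\g_1\cap\Lie H$, which contains $X$. Apply Remark~\ref{rmk:span}.

For (b) fix $\nu\in K'^*$ of trace zero and put $\delta_n=(\vartheta^n-\vartheta^{-n})/\nu\in F$. For a fixed nonzero $Y_2\in\g_{-2}$ one has
\[ Y_n=\exp\bigl(b(Y-\theta^nY)+b^2\delta_nY_2\bigr). \]
Choose $n_0>0$ with $\theta^{n_0}\equiv1$ modulo each prime of $\Sigma_2$. Put $x=[\exp X,\theta]$ and $y=\exp(\delta_{n_0}Y_2)$. Since $p^{2j}\equiv1\pmod4$, we have $\delta_{n_0p^{2j}}=\delta_{n_0}a_j^2$ with $a_j\in F$, and $a_j\to0$ at $\Sigma_2$.

Let $a\in R$ be close to $1$ at $\Sigma_1$, with $a/a_j$ close to $1$ at $\Sigma_2$. Let it have a fixed large valuation at the other primes of $q$ and be squarefree elsewhere. Put $b=-1/a$ and $n=n_0p^{2j}m'$. Here $m'\equiv1\pmod p$ is chosen so that $\theta^{n_0m'}\equiv1$ modulo the $k$-th power of every prime dividing $aq$.

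As $j$ grows, $\theta^n\to1$ at the primes of $q$, and $\delta_n/\delta_{n_0p^{2j}}\to1$ at $\Sigma_2$, uniformly in $m'$. So $Y_n$ tends to $y$ at $\Sigma_2$ and to $1$ at the other primes of $q$, and it is integral elsewhere. Since $\theta$ centralizes $y$, formula \eqref{eq:refl} with $m=1$ is the required relation.
\end{proof}

We return to arbitrary $K$-rank. If all stabilizers of a $G(F)$-set are open on a split unipotent group $N$, the action of $N(F)$ extends by continuity to $N(\A)$.

\begin{lemma}\label{lem:open}
Let $E\leqslant G(F)$ be open on $U^+$ and $U^-$. Then $E$ is open on every $G(F)$-conjugate of $Z$. If $Z',Z''$ are two such conjugates and $\Sigma_1,\Sigma_2$ are disjoint internal sets, then the actions of $Z'(\A_{\Sigma_1})$ and $Z''(\A_{\Sigma_2})$ on $G(F)/E$ commute.
\end{lemma}
\begin{proof}
By continuity we may take $\Sigma_1,\Sigma_2$ hyperfinite.

Let first $\rk_KG\geqslant2$. Each relative root $\beta$ is a sum of two roots $\gamma,\delta$ not proportional to it, and $[\g_\gamma,\g_\delta]=\g_\beta$ since $p>3$ \cite[Lemma 2]{LS}. Apply the commutator formula, first for $2\beta$ if that is a root, and then for $\beta$. It shows that a subgroup open on all $U_\gamma$ with $\gamma\notin\mathbb{Q}\beta$ is open on $U_\beta$. In the same way the elements of $U_\beta(\A_\Sigma)$ are products of elements of these $U_\gamma(\A_\Sigma)$, by identities that hold inside unipotent groups.

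Now $U_{-\beta}$ and such a $U_\gamma$ lie in a unipotent group which is a product of root subgroups. So the conjugate of $E$ by an element of $U_{-\beta}(F)$ is open on all these $U_\gamma$, and hence on all root subgroups. By Lemma~\ref{lem:KT} the same holds for all conjugates of $E$. Next, $U_{-\beta}(\A_{\Sigma_2})$ commutes with $U_\gamma(\A_{\Sigma_1})$ inside that unipotent group, and therefore also with $U_\beta(\A_{\Sigma_1})$. Finally, $Z'$ and $Z''$ are root subgroups for a common maximal split torus.

Let now $\rk_KG=1$, and let $N$ be as in Lemma~\ref{lem:rank-one}. Denote by $\mathcal{N}$ the set of $y\in N^-(\A_\Sigma)$ for which the stabilizers of all cosets $yE_q$ are open on $N$. It is closed and is normalized by $M(F)$, hence by $M(\A_\Sigma)$. It is closed under products, since the stabilizer of $yE_q$ contains some $E_{q'}$ when $y\in\mathcal{N}$. As $N^-$ has exponent $p$, the set $\mathcal{N}$ is a subgroup.

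Let $y$ and $X$ be as in Lemma~\ref{lem:rank-one}(a), and fix $q$. If $m\in M(F)$ is close to $1$ at $\Sigma$, then $my_\Sigma m^{-1}E_q=y_\Sigma E_q$. So the stabilizer of this coset is open on the line of $mX$. Such $m$ are Zariski dense in $M$. By Remark~\ref{rmk:span} we get $y_\Sigma\in\mathcal{N}$, and then $\mathcal{N}=N^-(\A_\Sigma)$. Taking $\Sigma$ large, we conclude that a subgroup open on $N^\pm$ is open on $y^{-1}Ny$ for all $y\in N^-(F)$.

For a minimal parabolic $F$-subgroup $P$ let $N_P\leqslant P$ be the corresponding conjugate of $N$. Let $\Omega$ be the set of those $P$ for which $E$ is open on $N_P$. The group $G(F)$ is doubly transitive on these subgroups, so we have just shown that $N_P(F)$ preserves $\Omega$ whenever $P\in\Omega$. The stabilizer of $\Omega$ therefore contains $Z^\pm(F)$ and $\lambda(F^*)$. It also contains $E$, and so the elements
\begin{equation}\label{eq:scale}
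[\lambda(1+s),\exp X_0]=\exp(sX_0)
\end{equation}
for $X_0$ in a lattice of $\g_1$. Thus it contains $V(F)$, and $\Omega$ consists of all minimal parabolic subgroups.

Apply Lemma~\ref{lem:rank-one}(b) with $q$ so divisible that $E_q$ fixes any given finite set of points of $G(F)/E$. It shows that $x_{\Sigma_1}$ and $y_{\Sigma_2}$ commute. Conjugate by $M(F)$, which is dense in $M(\A_{\Sigma_1})\times M(\A_{\Sigma_2})$. By Remark~\ref{rmk:span}, $Z(\A_{\Sigma_1})$ commutes with $Z^-(\A_{\Sigma_2})$. Double transitivity finishes the proof.
\end{proof}

\section{Commutators and symbols}\label{sec:symbols}
Fix a nonzero ideal $I$ of $O$. From now on $E=\langle U^+(IR),U^-(IR)\rangle$, and $o$ is the base point of $\mathcal{X}=G(F)/E$. By Lemma~\ref{lem:open} each conjugate $Z'$ of $Z$ has a continuous homomorphism
\[ \iota\colon Z'(\A)\to\operatorname{Sym}(\mathcal{X})\times G(\A), \]
where $\operatorname{Sym}(\mathcal{X})$ carries the topology of pointwise convergence.

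\begin{definition}
The values of the maps $\iota$ are called \emph{letters}. Denote by $\Gt$ the group they generate, by $\pi\colon\Gt\to G(\A)$ the projection and by $J$ its kernel. Let $\Gt_\Sigma$ be generated by the letters supported on $\Sigma$, and put $J_\Sigma=J\cap\Gt_\Sigma$. A superscript $\Sigma$ refers to the complement of $\Sigma$.
\end{definition}
By Lemma~\ref{lem:KT} and Tits' simplicity theorem, the conjugates of $Z(F)$ generate $G(F)$. So $G(F)\leqslant\Gt$, and $\Gt$ is transitive on $\mathcal{X}$. By Lemma~\ref{lem:open} the groups $\Gt_\Sigma$ and $\Gt^\Sigma$ commute, so a word $g$ in the letters factors as $g_\Sigma g^\Sigma$. The groups $\Gt_\Sigma$ are perfect, as one sees by conjugating letters with conjugates of $\lambda(t)$.

\begin{lemma}\label{lem:local}
There are conjugates $Z_1,\dots,Z_k$ of $Z^\pm$ by elements of $\langle U^+(I),U^-(I)\rangle$ such that for each $q$ the product $Z_1(q\Rh)\cdots Z_k(q\Rh)$ contains some $G(q'\Rh)$. If $q$ is standard, $q'$ can be taken standard.
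\end{lemma}
\begin{proof}
It is enough to prove the standard statement. The conjugates of $\g_2$ span $\g$, and $\langle U^+(I),U^-(I)\rangle$ is Zariski dense. So the $Z_i$ can be chosen with the product map smooth at the origin. This takes care of any finite set of places.

At almost all places $v$ the image of the integral points contains the first congruence subgroup. Its reduction has density at least $c>0$ in the finite group $G(O/v)$, with $c$ independent of $v$. So a bounded product of copies of this reduction and its inverse is a subgroup of index at most $1/c$. For large $v$ such a subgroup is all of $G(O/v)$. It remains to repeat the list of the $Z_i$ and its reverse a bounded number of times.
\end{proof}
It follows that $\pi$ is open, and by strong approximation it is onto. Moreover, the stabilizer of $o$ maps onto a group containing $G(I'\Rh)$ for a standard ideal $I'\neq0$.

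\begin{lemma}\label{lem:central}
The group $J$ is central in $\Gt$, meets the stabilizer of $o$ trivially, and is the union of the $J_\Sigma$ with $\Sigma$ hyperfinite.
\end{lemma}
\begin{proof}
Let $j\in J_\Sigma$ with $\Sigma$ hyperfinite. Approximating its letters at $\Sigma$ by $F$-rational ones, we get a net of words $\gamma\in G(F)$ with $\gamma_\Sigma\to j$. Since $\gamma\to1$ in $G(\A_\Sigma)$, we can write $\gamma=ymx$ with $y\in V^-(F)$, $m\in M(F)$ and $x\in V(F)$, all tending to $1$ at $\Sigma$.

By \eqref{eq:sl2} and \eqref{eq:scale}, the elements $x$ and $y$ are words of bounded length in rational letters, taken from finitely many fixed conjugates of $Z$ and tending to $1$ at $\Sigma$. Hence $m=m_\Sigma m^\Sigma$ with $m_\Sigma=y_\Sigma^{-1}\gamma_\Sigma x_\Sigma^{-1}\to j$. For $z\in Z(\A_\Sigma)$ one has
\[ m_\Sigma\iota(z)m_\Sigma^{-1}=m\iota(z)m^{-1}=\iota(mzm^{-1})\to\iota(z). \]
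So $j$ commutes with $\iota(Z(\A_\Sigma))$. Since $G(F)$ normalizes $J_\Sigma$, this group is central. By transitivity, a central element of $J$ that fixes $o$ is trivial.

Now let $j\in J$, and choose $\Sigma$ so that the letters of $j^\Sigma$ fix $o$. Any point of $\mathcal{X}$ is fixed by $j^{\Sigma'}$ for a large enough hyperfinite $\Sigma'\supseteq\Sigma$. The factor $j_{\Sigma'\setminus\Sigma}$ is central and fixes $o$, so it is trivial. Thus $j^\Sigma=1$ and $j\in J_\Sigma$.
\end{proof}
In particular $J$ is discrete, and the commutator of lifts to $\Gt$ depends continuously on a pair of elements of $G(\A)$.

Let $L/F$ be a finite separable extension, and let $R_{L/F}SL_2\to G$ be a homomorphism sending the root subgroups into $Z^\pm$. Use $\iota$ to lift them to $\tilde x_\pm\colon\A\otimes_F L\to\Gt$. For ideles $a,b$ of $L$ away from $S$ put
\[ w(a)=\tilde x_+(a)\tilde x_-(-a^{-1})\tilde x_+(a),\quad h(a)=w(a)w(1)^{-1},\quad c(a,b)=h(a)h(b)h(ab)^{-1}. \]
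The function $c$ takes values in $J$, is locally constant, and is trivial on $L^*\times L^*$. It is multiplicative with respect to partitions of the set of places. Outside a hyperfinite set $\Sigma_0\neq\varnothing$ it is trivial on units, since there the letters fix $o$.

The lifts $\tilde x_\pm$ are commutators with a diagonal element, so they satisfy the Steinberg relations. Hence \cite[\S5]{Mat} the symbol $(a,b)=[h(a),h(b)]=c(a,b^2)$ is bimultiplicative and skew-symmetric, and
\[ (a,1-a)=1,\qquad c(a,bd^2)=c(a,b)\,(a,d). \]

\begin{lemma}\label{lem:symbols}
The group $J(L)$ generated by the values of $c$ is finite, of order bounded in terms of $K$, $S$ and $[L:F]$.
\end{lemma}
\begin{proof}
Let $R_L$ be the ring of $S$-integers of $L$. The argument is modelled on the treatment of Mennicke symbols in \cite{CK,Mor}.

\emph{Reduction to one prime.} Let $a,b$ be supported on a hyperfinite $\Sigma\supseteq\Sigma_0$. Choose $b'\in L^*$ close to $b$ at $\Sigma$. Then choose $a'\in L^*$ close to $a$ at $\Sigma$ and to $1$ at the other zeros and poles of $b'$, whose remaining divisor is a single prime $\p$. The equality $c(a',b')=1$ gives $c(a,b)^{-1}=c(\varpi,u)_\p$, where $\varpi$ is a uniformizer and $u$ is a unit at $\p$.

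Given finitely many values of $c$, choose the corresponding primes $\p_i$ distinct. Repeat the argument on $\Sigma_0\cup\{\p_i\}$ with the pairs $(a,b_i)$, where $a$ has components $\varpi_i$ and $b_i$ has the single component $u_i$. One $a'$ serves for all $i$. So any finitely many values of $c$ have the form $c(\varpi,u)_\p$ with common $\p$ and $\varpi$. The same holds for the symbol $(\,,\,)$.

Let $J_2$ be generated by the values of $(\,,\,)$. Modulo $J_2$ the element $c(\varpi,u)_\p$ depends only on the square class of $u$. So the values of $c$ in $J(L)/J_2$ form a set of at most two elements, containing $1$ and closed under inversion. Thus $|J(L)/J_2|\leqslant2$.

\emph{There is $0\neq q\in R_L$, divisible by the places in $\Sigma_0$, with the following property.} Let $y$ be an integral idele on a hyperfinite set $\Sigma$, nowhere a unit, and divisible by $q$ at $\Sigma\cap\Sigma_0$. Then
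\begin{equation}\label{eq:star}
(1-yt,y)_\Sigma=1\quad\text{for all integral }t.
\end{equation}
Indeed, if $t_1=t+t_2(1-yt)$, then $1-yt=(1-yt_1)/(1-yt_2)$ and $(1-yt_i,y)=(1-yt_i,t_i)^{-1}$. Outside $\Sigma_0$ choose $t_2$ so that both $t_i$ are units. On $\Sigma_0$ fix $\rho$ so small that the symbol is trivial on pairs congruent to $1$ modulo $\rho$, and take $t_2=\rho^{-1}$. Then $\rho t_i\equiv1\pmod\rho$. If $q$ is small enough, continuity at $(1,\rho)$ gives $(1-yt_i,t_i)=1$.

For coprime nonzero $x,y\in R_L$ with $x\equiv1\pmod q$, let $\langle y,x\rangle$ be the part of $(y,x)$ at the primes of $x$. It is bimultiplicative, and by \eqref{eq:star} it depends only on $y$ modulo $x$. If $q\mid y$, it equals the part of $(x,y)$ at the primes of $y$, and so depends only on $x$ modulo $y$.

\emph{The exponent.} Let $\p\nmid q$, and let $u$ be a unit at $\p$. Choose $b\in qR_L$ of valuation $1$ at $\p$. Choose $a\equiv u\pmod\p$ with $a\equiv1\pmod{b\p^{-1}}$. Then $\langle b,a\rangle=(u,\varpi)_\p$.

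Let $\delta$ be the greatest common divisor of the degrees over $\mathbb{F}_\kappa$ of the places of $L$ above $S$. By Dirichlet's theorem there is $b'\equiv-b^{-1}\pmod a$ with $b'R_L=q\p'$, where the prime $\p'$ has degree $\delta\ell$ for a large prime number $\ell$. There is a matrix $T=\left(\begin{smallmatrix}a&b\\b'&d\end{smallmatrix}\right)\in SL_2(q)$.

Write $T^n=f+gT$ with $f,g\in R_L$, and put $x=f+ga$. The equation $\det T^n=1$ gives
\[ x\equiv a^n\pmod{bb'},\qquad g^2bb'\equiv-1\pmod x,\qquad x^2\equiv1\pmod{gq}. \]
If $g\neq0$, then $\langle g^2,x\rangle=\langle gq,x^2\rangle\langle q,x^2\rangle^{-1}=1$, and so $\langle bb',x\rangle^2=1$. If $g=0$, then $x$ is a unit. In both cases
\[ \langle b,a^n\rangle^2=\langle b',a^n\rangle^{-2}\quad\text{for all internal }n\geqslant0. \]
This function of $n$ is additive. It is trivial on the multiples of $\kappa^{\deg\p}-1$ and on those of $\kappa^{\deg\p'}-1$. The greatest common divisor of these numbers divides $\kappa^\delta-1$. Hence $(u,\varpi)_\p$ has order dividing $e=2(\kappa^\delta-1)$.

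By \eqref{eq:star} the map $u\mapsto(u,\varpi)_\p$ factors through $(R_L/\p)^*$. Modulo $e$-th powers this group has order at most $e$. So every finite set of generators of $J_2$ lies in a group of order at most $e$, and $|J_2|\leqslant e$.
\end{proof}

Let $\Sigma_b$ be the finite set of places outside $S$ where $G$ is not quasi-split. Put $J'=J\cap\Gt^{\Sigma_b}$. It is the union of the groups $J_\Sigma$ with $\Sigma$ hyperfinite and disjoint from $\Sigma_b$.

\begin{lemma}\label{lem:good}
The group $J'$ is finite.
\end{lemma}
\begin{proof}
It suffices to bound $|J_\Sigma|$ independently of $\Sigma$. We use the theory of Jordan pairs \cite{Loos}. The space $\g_2$ is an absolutely simple Jordan algebra, of degree $r$ say, with unit $\log x_+(1)$. Over a separable closure, a complete system of primitive idempotents determines $r$ commuting long root subgroups $SL_2$ of $G$. So an element of $\g_2(F)$ with separable generic polynomial generates an \'etale algebra $L$ of degree $r$ and yields a homomorphism $R_{L/F}SL_2\to G$ as above.

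If $G$ is quasi-split at $v$, then $\g_2(K_v)$ contains a highest root vector. A suitable multiple of an $M(K_v)$-conjugate of it is a primitive idempotent. So some element of $\g_2(K_v)$ has a separable generic polynomial with a root in $K_v$. By weak approximation we can choose $L$ with a place of degree one over each $v\in\Sigma$. These places give a homomorphism $SL_2(\A_\Sigma)\to G(\A_\Sigma)$ which is a long root subgroup at every place.

For a quasi-split simply connected absolutely almost simple group over an infinite field $k$, the group $H_2(G(k),\mathbb{Z})$ is generated by the Steinberg cocycles $c(a,b)$ of a long root $SL_2$ \cite{Mat,Deo}. This applies to all residue fields of $\A_\Sigma$, which are ultraproducts of local fields.

The ring $\A_\Sigma$ is von Neumann regular, and the groups $G(\A_{\Sigma'})$, $\Sigma'\subseteq\Sigma$, are perfect. By the K\"unneth formula $\Sigma'\mapsto H_2(G(\A_{\Sigma'}),\mathbb{Z})$ is a sheaf on the spectrum of $\A_\Sigma$. Homology commutes with direct limits, so its stalks are the groups $H_2(G(k),\mathbb{Z})$. By compactness $H_2(G(\A_\Sigma),\mathbb{Z})$ is generated by Steinberg cocycles.

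Since $\Gt_\Sigma$ is perfect, this group maps onto $J_\Sigma$. Thus $J_\Sigma$ lies in the product of the groups $J(L_i)$ for the at most $r$ fields $L_i$ that make up $L$. Apply Lemma~\ref{lem:symbols}.
\end{proof}

\begin{lemma}\label{lem:bad}
The group $J/J'$ is finite.
\end{lemma}
\begin{proof}
Fix $v\in\Sigma_b$, and let $k$ be the ultrapower of $K_v$. The group $\overline{G}=\Gt_{\{v\}}/(J_{\{v\}}\cap J')$ is a perfect central extension of $G(k)$, and we must show that its kernel $\overline{J}$ is finite. Let $A$ be a maximal $K_v$-split torus, $M_v$ its centralizer and $W$ the Weyl group. Let $U_v$ be the unipotent radical of a minimal parabolic subgroup containing $M_v$. The group $U_v(k)$ and the root subgroups have canonical lifts to $\overline{G}$, compatible with conjugation \cite[\S1]{Deo}.

\emph{Lifts of $a\in A(k)$ and $m\in M_v(k)$ commute.} This step follows \cite{PRap}. By bimultiplicativity we may assume that $m$ is regular semisimple and $a=\mu(s)$ for a cocharacter $\mu$. Choose $\gamma\in G(F)$ close to $m$ at $v$. Its centralizer $T$ is conjugate to that of $m$ by an element of $G(k)$ close to $1$, which turns $\mu$ into a cocharacter $\mu'$ of $T$.

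The field of definition $L$ of $\mu'$ has a place of degree one over $v$. Choose $z\in L^*$ close to $s$ at this place and to $1$ at the other places over $\Sigma_b$. Then $\gamma'=N_{L/F}(\mu'(z))\in T(F)$ is close to $a$ at $v$ and to $1$ at the rest of $\Sigma_b$. Decomposing the relation $[\gamma',\gamma]=1$ in $\Gt$ by places, we see that the commutator of the lifts of $a$ and $m$ lies in $J'$.

\emph{Bounded elements.} Let $G_0\leqslant G(k)$ consist of the elements whose entries are bounded by standard elements, and let $G_1$ consist of those infinitely close to $1$. Then $G_0/G_1=G(K_v)$. The group $G_1$ is generated by its intersections with the $Z_i$, and these consist of commutators in $G_1$. So $G_1$ is perfect.

By Lemmas~\ref{lem:local} and~\ref{lem:central} the extension splits over the ultrapower of a compact open subgroup of $G(K_v)$. The lift of $G_1$ is unique, hence normal in the preimage of $G_0$. The quotient is a central extension of $G(K_v)$ that splits over an open subgroup. Two splittings agree on a commutator subgroup, which is open, so this is a topological central extension. The topological fundamental group of $G(K_v)$ is finite \cite{PRag}. Therefore the derived group $\overline{G}_0$ of the preimage of $G_0$ meets $\overline{J}$ in a finite group. It contains the canonical lifts of bounded unipotent elements, since these lifts are commutators with a standard element of $A$.

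\emph{The torus.} Let $A'\leqslant A(k)$ be generated by the values of all cocharacters at the internal powers of a uniformizer. Its preimage $\overline{A}'$ is an abelian group on which $W$ acts. Put $\overline{A}_1=[\overline{A}',W]$. Its image has finite index in $A'$, and $\overline{A}_1\cap\overline{J}$ is a quotient of the finite group $H_1(W,A')$. Elements of $\overline{A}_1$ with bounded image lie in $\overline{G}_0(\overline{A}_1\cap\overline{J})$.

\emph{Iwasawa decomposition.} We claim that $\overline{G}$ equals $\mathcal{Y}=\overline{G}_0\overline{A}_1U_v(k)$. It is enough to show that $\mathcal{Y}w\subseteq\mathcal{Y}$ for each $w\in\overline{G}_0$ representing a simple reflection $s_\alpha$, because these elements and $U_v(k)$ generate $\overline{G}$. This reduces to $uw\in\mathcal{Y}$ for $u\in U_\alpha(k)$, which is clear if $u$ is bounded.

Otherwise $u=au_0a^{-1}$, where $a\in\overline{A}_1$ expands $U_\alpha$, and $u_0$ is bounded but not in $G_1$. Then $u_0w=u^-mu'$ with bounded $u^-\in U_{-\alpha}(k)$ and $u'\in U_\alpha(k)$, and with $m\in\overline{G}_0$ lying over $M_v(k)$. As $a$ commutes with $m$,
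\[ uw=(au^-a^{-1})\cdot m\cdot au'(w^{-1}a^{-1}w). \]
The first factor is bounded, so $uw\in\mathcal{Y}$.

Finally, let $gau\in\overline{J}$ with $g\in\overline{G}_0$, $a\in\overline{A}_1$ and $u\in U_v(k)$. Then $a$ and $u$ have bounded images. Hence $\overline{J}=(\overline{G}_0\cap\overline{J})(\overline{A}_1\cap\overline{J})$ is finite.
\end{proof}

\section{Proof of the main result}
\begin{theorem}\label{thm:fact}
Let $K$ be a global function field of characteristic $p>3$, and let $G$ be a simply connected, absolutely almost simple, isotropic $K$-group of $S$-rank at least $2$. Then for every nonzero ideal $I$ of $O$ there is a natural number $N$ such that
\[ \bigl(U^+(I)\,U^-(I)\bigr)^N \]
is a subgroup of finite index in $G(O)$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:good} and~\ref{lem:bad} the group $J$ is finite. Let $\gamma\in G(I'R)$. By Lemma~\ref{lem:local} there is $g\in\Gt$ fixing $o$ with $\pi(g)=\pi(\gamma)$. Then $\gamma o=(\gamma g^{-1})o$ lies in the finite set $Jo$. Therefore $E$ has finite index in $G(R)$.

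By saturation $G(R)$ is a finite union of translates of a bounded product of the groups $U^\pm(IR)$. By transfer the same holds for $G(O)$ and $U^\pm(I)$. So $\langle U^+(I),U^-(I)\rangle$ has finite index. It is covered by finitely many translates of a bounded product by its own elements, and so is itself a bounded product.
\end{proof}

A subset of a group has \emph{finite width} if every element of the subgroup it generates is a product of boundedly many elements of the subset and their inverses.

\begin{theorem}\label{thm:width}
Under the assumptions of Theorem~\ref{thm:fact}, let $\Gamma\leqslant G(K)$ be commensurable with $G(O)$. Then
\begin{itemize}
\item every conjugacy class of $\Gamma$ has finite width;
\item the set of values of any word in $\Gamma$ has finite width;
\item in particular, $\Gamma$ has finite commutator width.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\gamma\in\Gamma$ be noncentral, and let $C$ consist of $1$ and the conjugates of $\gamma^{\pm1}$. Call a subset of $\Gamma$ \emph{small} if finitely many translates of a power of $C$ cover it. Products of small sets are small. It suffices to show that $\Gamma$ is small, for then every subset containing $C$ has finite width. This includes the values of a nontrivial word, together with their inverses: they are not all central, since $\Gamma$ contains a nonabelian free subgroup.

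By the normal subgroup theorem \cite[Chapter VIII]{Mar}, $\langle C\rangle$ contains a normal subgroup $\Delta$ of finite index in $G(O)$. The $G(O)$-class of an element of $\Delta$ is a finite union of $\Delta$-classes, so it lies in a power of $C$. We may therefore assume $\Gamma=G(O)$.

By Theorem~\ref{thm:fact} it is enough to show that $U^\pm(O)$ is small. For this it is enough to treat the unipotent radical $V'$ of each maximal parabolic $K$-subgroup $M'V'$. Let $\mathfrak{v}_i$ be its graded pieces. Then $\mathfrak{v}_1$ is irreducible over $K$ and $[\mathfrak{v}_1,\mathfrak{v}_i]=\mathfrak{v}_{i+1}$ \cite{ABS}.

The group $M'(O)$ is infinite. If $\rk_KG\geqslant2$, the derived group of $M'$ is isotropic, and otherwise this follows from the three cases in Lemma~\ref{lem:rank-one}. The identity component of the Zariski closure of $M'(O)$ is a nontrivial normal subgroup of $M'$, so it acts nontrivially on $\mathfrak{v}_1$. Hence $\sum_j(m_j-1)\mathfrak{v}_1=\mathfrak{v}_1$ for finitely many $m_j\in M'\cap\langle C\rangle$.

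The products $\prod_j[m_j,x_j]$ with $x_j\in V'(O)$ lie in a fixed power of $C$, and their images contain an $O$-lattice of $\mathfrak{v}_1$. Iterated commutators with finitely many elements of $V'(O)$ give the same for each $\mathfrak{v}_i$. So $V'(O)$ is small.
\end{proof}

\section{Final remarks}
The finiteness of the index in Theorem~\ref{thm:fact} goes back to Raghunathan \cite{Rag} and Venkataramana \cite{Ven}. The new assertion is the bound on the length. The rank assumption cannot be dropped: $SL_2(\mathbb{F}_\kappa[t])$ is an amalgamated product, and the length of the normal form rules out a bounded factorization.

The proof gives no explicit value of $N$. It also does not give the bound independent of the conjugacy class that is conjectured in \cite{AM}; only finiteness is obtained.

Two families over function fields are left untouched. The first consists of the groups in characteristics $2$ and $3$, which were excluded in order to use the exponential map, Jordan algebras and the surjectivity of brackets. The second consists of the anisotropic groups of type $\mathsf{A}$, where there are no unipotent subgroups to start from.

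\begin{thebibliography}{KMRT}
\bibitem[ABS]{ABS} H. Azad, M. Barry, G. Seitz, \emph{On the structure of parabolic subgroups}, Comm. Algebra 18 (1990).
\bibitem[AM1]{AM} N. Avni, C. Meiri, \emph{Conjugacy width in uniform higher rank arithmetic groups}, arXiv:2304.13173.
\bibitem[AM2]{AM2} N. Avni, C. Meiri, \emph{Bounded generation for $SL_n(\Lambda)$}, arXiv:2504.15383.
\bibitem[BM]{BM} M. Burger, N. Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. 1 (1999).
\bibitem[CK]{CK} D. Carter, G. Keller, \emph{Bounded elementary generation of $SL_n(\mathcal{O})$}, Amer. J. Math. 105 (1983).
\bibitem[CM]{CM} V. Chernousov, A. Merkurjev, \emph{R-equivalence and special unitary groups}, J. Algebra 209 (1998).
\bibitem[Deo]{Deo} V. Deodhar, \emph{On central extensions of rational points of algebraic groups}, Amer. J. Math. 100 (1978).
\bibitem[DV]{DV} R. K. Dennis, L. Vaserstein, \emph{On a question of M. Newman on the number of commutators}, J. Algebra 118 (1988).
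\bibitem[ER]{ER} I. Erovenko, A. Rapinchuk, \emph{Bounded generation of $S$-arithmetic subgroups of isotropic orthogonal groups over number fields}, J. Number Theory 119 (2006).
\bibitem[Gil]{Gil} P. Gille, \emph{Le probl\`eme de Kneser--Tits}, Ast\'erisque 326 (2009).
\bibitem[Har]{Har} G. Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. 274/275 (1975).
\bibitem[Kal]{vdK} W. van der Kallen, \emph{$SL_3(\mathbb{C}[X])$ does not have bounded word length}, Lecture Notes in Math. 966, 1982.
\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, \emph{The book of involutions}, AMS, 1998.
\bibitem[KPV]{KPV} B. Kunyavskii, E. Plotkin, N. Vavilov, \emph{Uniform bounded elementary generation of Chevalley groups}, arXiv:2307.15756.
\bibitem[Loo]{Loos} O. Loos, \emph{Jordan pairs}, Lecture Notes in Math. 460, 1975; \emph{On algebraic groups defined by Jordan pairs}, Nagoya Math. J. 74 (1979).
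\bibitem[LS]{LS} A. Luzgarev, A. Stavrova, \emph{Elementary subgroup of an isotropic reductive group is perfect}, St. Petersburg Math. J. 23 (2012).
\bibitem[Mar]{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[Mat]{Mat} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. 2 (1969).
\bibitem[Mor]{Mor} D. W. Morris, \emph{Bounded generation of $SL(n,A)$ (after D. Carter, G. Keller and E. Paige)}, New York J. Math. 13 (2007).
\bibitem[Nic]{Nica} B. Nica, \emph{On bounded elementary generation for $SL_n$ over polynomial rings}, Israel J. Math. 225 (2018).
\bibitem[Pra]{Pra} G. Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. 105 (1977).
\bibitem[PRg]{PRag} G. Prasad, M. S. Raghunathan, \emph{Topological central extensions of semi-simple groups over local fields I, II}, Ann. of Math. 119 (1984).
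\bibitem[PR1]{PRap} G. Prasad, A. Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).
\bibitem[PR2]{PRap2} G. Prasad, A. Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, arXiv:1503.03713.
\bibitem[Rag]{Rag} M. S. Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IH\'ES 46 (1976); \emph{II}, Invent. Math. 85 (1986).
\bibitem[Smo]{Smo} A. Smolensky, \emph{Commutator width of Chevalley groups over rings of stable rank $1$}, arXiv:1410.3427.
\bibitem[Tav]{Tav} O. Tavgen, \emph{Bounded generation of Chevalley groups over rings of algebraic $S$-integers}, Math. USSR Izv. 36 (1991).
\bibitem[Tit]{Tits} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9, 1966.
\bibitem[Tro]{Trost} A. Trost, \emph{Bounded generation by root elements for Chevalley groups defined over rings of integers of function fields with an application in strong boundedness}, arXiv:2108.12254.
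\bibitem[Vas]{Vas} L. Vaserstein, \emph{On the group $SL_2$ over Dedekind rings of arithmetic type}, Math. USSR Sb. 18 (1972).
\bibitem[Ven]{Ven} T. N. Venkataramana, \emph{On systems of generators of arithmetic subgroups of higher rank groups}, Pacific J. Math. 166 (1994).
\bibitem[VW]{VW} L. Vaserstein, E. Wheland, \emph{Commutators and companion matrices over rings of stable rank $1$}, Linear Algebra Appl. 142 (1990).
\bibitem[Wan]{Wang} S. Wang, \emph{On the commutator group of a simple algebra}, Amer. J. Math. 72 (1950).
\end{thebibliography}

\end{document}
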